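\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\zb}{\overline{z}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}

\title[Compactness and the necessity of property $(\widetilde P)$]
{Compactness of the $\overline{\partial}$-Neumann operator, Hankel operators,
and the necessity of property $(\widetilde P)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

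\begin{abstract}
Let $\D\subset\C^2$ be a smooth bounded pseudoconvex domain whose points of
infinite type have surface measure zero. We prove that the $\dbar$-Neumann
operator is compact if and only if the compact set $b\D$ has McNeal's property
$(\Pt)$. Equivalently, $b\D$ carries no Levi flat measure, a generalization of
an analytic disc. The same holds for $(0,n-1)$-forms in $\C^n$. No convexity or
symmetry is assumed. On these domains, a Hankel operator on $(0,n-2)$-forms with
$C^1$ symbol is compact precisely when the symbol is holomorphic along all Levi
flat measures. We also show that the hypothesis on the measure cannot be dropped:
among all smooth bounded pseudoconvex domains in $\C^2$, compactness is not a
$G_\delta$ property, so that no condition of the form of $(P)$ or $(\Pt)$ can
characterize it.
\end{abstract}

\maketitle

\section{Introduction and Results}

Throughout, $\D$ is a bounded pseudoconvex domain in $\C^n$, $n\geq2$, with
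$C^\infty$ boundary, and $N_q$ is its $\dbar$-Neumann operator on $(0,q)$-forms.
We write $\sigma$ for surface measure on $b\D$ and $H_p$ for the complex tangent
space at $p\in b\D$. A smooth real vector field on $b\D$ with values in $H$ is
called \emph{horizontal}; divergences are taken with respect to $\sigma$. Let $W$
be the set of boundary points where the whole Levi form vanishes. Let
$W_\infty\subset W$ be the set of points of infinite commutator type, where the
horizontal fields and their iterated brackets fail to span the tangent space.
Both sets are compact. For $n=2$ they consist of the weakly pseudoconvex points
and of the points of infinite type, respectively.

For a complex subspace $\Pi\subset\C^n$ of dimension $n-1$, let $\nabla_\Pi$ and
$\Delta_\Pi$ be the Euclidean gradient and Laplacian in the directions of $\Pi$.
A compact set $E\subset\C^n$ has \emph{property $(\Pt_{n-1})$} if for every $A>0$
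there is a smooth real function $\lambda$ near $E$ with
\begin{equation}\label{Ptilde}
\Delta_\Pi\lambda\geq A+|\nabla_\Pi\lambda|^2\quad\text{on $E$, for all $\Pi$.}
\end{equation}
For $n=2$, this asks for functions with self-bounded gradient and arbitrarily
large complex Hessian. It is McNeal's condition \cite{McNeal02}, in the version
for compact sets used in \cite{FuStraube02}, section 5, and in
\cite{Yuan26}.\footnote{The functions are defined only near $E$. When $E=b\D$,
we neither require nor assert that they extend to $\D$ with self-bounded
gradient.} Catlin's property $(P_{n-1})$, which is stronger, asks instead for
$0\leq\lambda\leq1$ and $\Delta_\Pi\lambda\geq A$.

These properties were introduced as sufficient conditions for compactness of the
$\dbar$-Neumann operator (\cite{Catlin84,McNeal02}). A central problem since then
has been to decide to what extent they are necessary, and to identify the
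structure in the boundary that obstructs compactness; see \cite{FuStraube01} and
\cite{StraubeBook}, chapter 4. Necessity has been proved under strong structural
hypotheses, notably for convex domains (\cite{FuStraube98}) and for complete
Hartogs domains in $\C^2$ (\cite{ChristFu05}). Three examples limit what can be
true in general. Absence of analytic discs does not give compactness in $\C^2$
(\cite{Matheos}). In $\C^3$, Wang, Yuan, and Zhang \cite{WYZ26} found a domain
with compact $N_1$ and a disc in the boundary, so that $(\Pt_1)$ is not necessary
there. In $\C^2$, Yuan \cite{Yuan26} has shown that $(P_1)$ is not necessary. His
domain does satisfy $(\Pt_1)$.

Our main result is that for $(0,n-1)$-forms, and so for the whole problem in
$\C^2$, McNeal's property is necessary whenever $W_\infty$ has measure zero. It
also identifies the obstruction. We say that a probability measure $\mu$ on $b\D$
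has \emph{finite (horizontal Fisher) information} if for each horizontal field
$X$ there is a constant $C_X$ such that
\begin{equation}\label{Fisher}
\Big|\int Xg\,d\mu\Big|\leq C_X\|g\|_{L^2(\mu)},\qquad g\in C^\infty(b\D).
\end{equation}
If in addition $\supp\mu\subset W$, we call $\mu$ a \emph{Levi flat measure}. For
example, if $b\D$ contains a piece of a complex hypersurface, its volume measure
times the square of a normalized cutoff function is Levi flat.

\begin{theorem}\label{ThmMain}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$, $n\geq2$. If
$N_{n-1}$ is compact, then every compact set $E\subset b\D$ with $\sigma(E)=0$
has property $(\Pt_{n-1})$. If $\sigma(W_\infty)=0$, the following are
equivalent.
\begin{enumerate}
\item[(i)] $N_{n-1}$ is compact.
\item[(ii)] $b\D$ has property $(\Pt_{n-1})$.
\item[(iii)] $W_\infty$ has property $(\Pt_{n-1})$.
\item[(iv)] For every $A>0$ there is a horizontal field $Y$ with
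$\dv Y\geq A+|Y|^2$ on $W_\infty$.
\item[(v)] $b\D$ carries no Levi flat measure.
\end{enumerate}
Each of (ii)--(v) implies (i) also when $\sigma(W_\infty)>0$.
\end{theorem}

The main new point is that (i) implies the other conditions. The sufficiency of
(ii) is in essence McNeal's theorem, and tangential variants of it are in
\cite{Zhang17}; we give a proof that needs the weights only near $W_\infty$.
Condition (iv) says that slow complex tangential flows can expand surface measure
arbitrarily fast at $W_\infty$. It is a necessary and sufficient counterpart of
Straube's sufficient flow conditions \cite{Straube04}. By \cite{WYZ26}, the
theorem has no analogue for $N_1$ in $\C^3$: the weakly pseudoconvex set of that
example has measure zero. Under a comparable eigenvalues condition at level $q$,
however, one may replace $N_{n-1}$ by $N_q$ in (i), by \cite{CSS20}, Theorem 3.

Since (iii) refers only to a subset of $\C^n$, we obtain a comparison principle.

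\begin{corollary}\label{Cor}
Let $\D$ and $\D'$ be smooth bounded pseudoconvex domains in $\C^n$. Suppose that
$W_\infty(\D')$ has $(2n-1)$-dimensional Hausdorff measure zero and is contained
in $b\D$. If $N_{n-1}$ is compact on $\D$, then it is compact on $\D'$.
\end{corollary}

In particular, when $W_\infty$ has measure zero, compactness depends on this set
alone, and not on the rate at which the Levi form degenerates there.

\smallskip

We turn to Hankel operators. Let $K^2_{(0,q)}(\D)$ be the space of $\dbar$-closed
forms in $L^2_{(0,q)}(\D)$, let $A^2_{(0,q)}(\D)$ be the subspace of forms with
holomorphic coefficients, and let $P_q$ be the orthogonal projection onto
$K^2_{(0,q)}(\D)$. For a symbol $\phi$, put $H^q_\phi f=\phi f-P_q(\phi f)$. On
convex domains, compactness of $H^q_\phi$ for $\phi\in C^1(\Dc)$ is equivalent to
$\phi$ being holomorphic along the $(q+1)$-dimensional varieties in the boundary.
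This is due to \v{C}u\v{c}kovi\'{c} and \c{S}ahuto\u{g}lu \cite{CuSa09} in the
smooth case in $\C^2$, and to \c{C}elik, \c{S}ahuto\u{g}lu, and Straube
\cite{CSS20,CSS20b} in general; see also \cite{Zimmer21}. Without convexity,
Levi flat measures take over the role of the varieties. We write $\dbar_b\phi$
for the tangential part of $\dbar\phi$ on $b\D$.

\begin{theorem}\label{ThmHankel}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$, $n\geq2$, with
$\sigma(W_\infty)=0$, and let $\phi\in C^1(\Dc)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $H^{n-2}_\phi$ is compact on $K^2_{(0,n-2)}(\D)$.
\item[(ii)] $H^{n-2}_\phi$ is compact on $A^2_{(0,n-2)}(\D)$.
\item[(iii)] $\dbar_b\phi=0$ on the support of every Levi flat measure.
\end{enumerate}
\end{theorem}

For $n=2$ these are the usual Hankel operators on the Bergman space.

\smallskip

The theorem of Christ and Fu \cite{ChristFu05} needs no hypothesis on
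$\sigma(W_\infty)$. One might therefore hope to remove it from Theorem
\ref{ThmMain}, perhaps after weakening $(\Pt)$ further. Our last result rules
this out. We give the Cantor space $\{0,1\}^{\mathbb N}$ the product topology.

\begin{theorem}\label{ThmExample}
There are smooth bounded pseudoconvex domains $\D_\omega\subset\C^2$, depending
continuously in the $C^\infty$ topology on $\omega\in\{0,1\}^{\mathbb N}$, such
that
\begin{enumerate}
\item[(i)] no $b\D_\omega$ has property $(\Pt_1)$;
\item[(ii)] $N_1$ is not compact on $\D_\omega$ for all $\omega$ in a dense
$G_\delta$ set;
\item[(iii)] $N_1$ is compact on $\D_\omega$ if all but finitely many entries of
$\omega$ equal $1$.
\end{enumerate}
\end{theorem}

The parameters in (iii) are dense. By (ii) and Baire's theorem, the parameters
with compact $N_1$ do not form a $G_\delta$ set. Now consider any condition which,
like $(P)$ and $(\Pt)$, asks for each $A\in\mathbb N$ for auxiliary functions or
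fields obeying inequalities that persist under small smooth perturbations of the
boundary. Such a condition defines a $G_\delta$ set. Hence no such condition
characterizes compactness on all smooth bounded pseudoconvex domains in $\C^2$.
We do not know whether the necessary condition in the first assertion of
Theorem \ref{ThmMain}, which is not of this form, is always sufficient.

The proof of Theorem \ref{ThmMain} starts from the fact that maximal estimates
always hold for $(0,n-1)$-forms. They reduce compactness to a question about a
real scalar operator, the sub-Laplacian of $b\D$, which obeys a maximum principle.
Compactness forces the Dirichlet eigenvalues of small neighborhoods of a null set
to be large. Large eigenvalues yield positive supersolutions, and they also make
these supersolutions twice differentiable, although the operator need not be
hypoelliptic. Taking logarithms produces McNeal's weights.

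Section 2 contains the proofs of Theorem \ref{ThmMain} and Corollary \ref{Cor}.
Theorems \ref{ThmHankel} and \ref{ThmExample} are proved in sections 3 and 4. The
passage between $\D$ and its boundary is carried out in the appendix, section 5.

\section{Proofs of Theorem \ref{ThmMain} and Corollary \ref{Cor}}

Let $\rho$ be a smooth defining function that equals the signed distance near
$b\D$. Let $X_1,\dots,X_{2n}$ be the orthogonal projections onto $H$ of the real
coordinate fields of $\C^n$. Every $Y\in H$ satisfies
$Y=\sum\langle Y,X_j\rangle X_j$ and $|Y|^2=\sum\langle Y,X_j\rangle^2$. For
functions on $b\D$, put
\[
\nabla_bv=\sum_j(X_jv)X_j,\qquad \Delta_b=\dv\nabla_b=-\sum_jX_j^*X_j,\qquad
\E(v)=\int_{b\D}|\nabla_bv|^2d\sigma .
\]
In this section functions are real, and $\|\cdot\|$ and $\|\cdot\|_s$ are the
$L^2$ and Sobolev norms on $b\D$.

A \emph{Weyl sequence} is a sequence $v_k\in C^\infty(b\D)$ with $\|v_k\|=1$,
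$\sup_k\E(v_k)<\infty$, and $v_k\to0$ weakly in $L^2$. Let $Z$ be the closed set
of those $p\in b\D$ for which every neighborhood of $p$ supports a Weyl sequence.
Near a point outside $W_\infty$, H\"ormander's theorem \cite{Hormander67} gives
$\|v\|_\ep^2\lesssim\E(v)+\|v\|^2$ for some $\ep>0$. Thus $Z\subset W_\infty$.
Moreover, if $\zeta\in C^\infty(b\D)$ is supported outside $Z$, then
\begin{equation}\label{offZ}
v\mapsto\zeta v\ \text{ is compact from }\
\big(C^\infty(b\D),(\E+\|\cdot\|^2)^{1/2}\big)\ \text{ to }\ L^2(b\D).
\end{equation}
Indeed, by a partition of unity we may assume that $\supp\zeta$ supports no Weyl
sequence. If \eqref{offZ} failed, there would be a bounded sequence $v_k$ with
$\zeta v_k$ weakly convergent and $\|\zeta(v_{k+1}-v_k)\|\geq c>0$. The normalized
differences would form a Weyl sequence. Lemma \ref{LemTransfer} in the appendix
shows that
\begin{equation}\label{NZ}
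N_{n-1}\text{ is compact}\quad\Longleftrightarrow\quad Z=\emptyset .
\end{equation}

For $v\in W^1(b\D)$, a horizontal field $X$, and smooth $g$, integration by parts
gives
\begin{equation}\label{parts}
\Big|\int(Xg)v^2d\sigma\Big|=\Big|\int gv\,(2Xv+v\dv X)\,d\sigma\Big|
\leq C_X\big(\E(v)+\|v\|^2\big)^{1/2}\|gv\|.
\end{equation}
Consequently, if $\|v_k\|=1$ and $\E(v_k)$ is bounded, every weak$^*$ limit of the
measures $v_k^2\sigma$ has finite information. For a Weyl sequence, the limit is
supported in $Z$, by \eqref{offZ}. Therefore
\begin{equation}\label{Zmeasure}
\text{for each neighborhood $U$ of a point of $Z$, the set $U\cap Z$ carries a
Levi flat measure.}
\end{equation}

The next lemma is the heart of the matter. For elliptic operators, the link
between spectral lower bounds and positive supersolutions is the classical
Allegretto--Piepenbrink principle (\cite{CFKS}, chapter 2). Dirichlet eigenvalues
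were related to $(P)$ and $(\Pt)$ for planar sets in \cite{FuStraube02}, and
positive resolvents supply the weights in the example of \cite{Yuan26}. Our
operator is degenerate, and we obtain regularity by the method of Kohn and
Nirenberg \cite{KohnNirenberg65}.

\begin{lemma}\label{LemKey}
Let $E\subset b\D$ be compact, and let $V_0\geq0$ be a smooth function on $b\D$
with zero set $E$. The following are equivalent.
\begin{enumerate}
\item[(a)] $E$ carries no probability measure with finite information.
\item[(b)] For every $A>0$ there is $t>0$ such that
$\frac12\E(v)+t\int V_0v^2d\sigma\geq A\|v\|^2$ for all $v\in C^\infty(b\D)$.
\item[(c)] For every $A>0$ there is $f\in C^\infty(b\D)$ with
$\Delta_bf\geq A+|\nabla_bf|^2$ on $E$.
\item[(d)] For every $A>0$ there is a horizontal field $Y$ with
$\dv Y\geq A+|Y|^2$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (b) fails for some $A$, there are smooth functions $v_k$ with
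\begin{equation}\label{concentrate}
\|v_k\|=1,\qquad\E(v_k)\leq2A,\qquad\int V_0v_k^2\,d\sigma\leq A/k .
\end{equation}
A weak$^*$ limit of $v_k^2\sigma$ is supported in $E$ and has finite information.
So (a) implies (b).

Assume (b). Let $\Delta$ be the Laplace--Beltrami operator of $b\D$, put
$\Lambda=(1-\Delta)^{1/2}$, and let $s=n+2$. Then $W^s(b\D)$ embeds compactly in
$C^2(b\D)$. The operators $\Lambda^{\pm s}X_j\Lambda^{\mp s}-X_j$ have order zero.
Hence there is a constant $C_0$, \emph{depending only on $\D$}, such that for
smooth $w$ and $v=\Lambda^sw$,
\begin{equation}\label{commute}
\langle-\Lambda^s\Delta_bw,v\rangle
=\sum_j\langle\Lambda^sX_j\Lambda^{-s}v,\Lambda^{-s}X_j\Lambda^sv\rangle
\geq\tfrac12\E(v)-C_0\|v\|^2 .
\end{equation}
Given $A$, use (b) to choose $V=tV_0$ with
\begin{equation}\label{coercive}
\tfrac12\E(v)+\int Vv^2d\sigma\geq(A+C_0+1)\|v\|^2,\qquad v\in W^1(b\D).
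\end{equation}
For $\ep>0$, the operator $-\Delta_b-\ep\Delta+V-A$ is elliptic, self-adjoint,
and bounded below by $1$. So there is a smooth solution of
\begin{equation}\label{regularized}
(-\Delta_b-\ep\Delta+V-A)w_\ep=1,\qquad\|w_\ep\|\leq\|1\|.
\end{equation}
Pairing this equation with $w_\ep^-=\max(-w_\ep,0)$ gives
$\int w_\ep^-d\sigma\leq-\|w_\ep^-\|^2$. Thus $w_\ep\geq0$.

Now apply $\Lambda^s$ to \eqref{regularized} and pair with $v=\Lambda^sw_\ep$. The
term containing $\ep$ is nonnegative, and $[\Lambda^s,V]$ has order $s-1$. By
\eqref{commute} and \eqref{coercive},
\[
\|w_\ep\|_s^2\leq\big(\|1\|+C_V\|w_\ep\|_{s-1}\big)\|w_\ep\|_s ,
\]
with $C_V$ independent of $\ep$. Since
$C_V\|w_\ep\|_{s-1}\leq\frac12\|w_\ep\|_s+C_V'\|w_\ep\|$, the family $w_\ep$ is
bounded in $W^s$. Along a sequence $\ep\to0$ it converges in $C^2$ to a function
$w\geq0$ with
\[
-\Delta_bw+(V-A)w=1 .
\]
A zero of $w$ would be a minimum, where $\Delta_bw\geq0$, and this contradicts the
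equation. So $w>0$. The function $f=-\log w$ satisfies
\[
\Delta_bf-|\nabla_bf|^2=-\frac{\Delta_bw}{w}=A+\frac1w>A\quad\text{on }E .
\]
A smooth approximation of $f$ in $C^2$ gives (c).

To get (d) from (c), take $Y=\nabla_bf$. Finally, let $\mu$ be a probability
measure on $E$ with finite information. Write a horizontal field as
$Y=\sum y_jX_j$ with $\sum y_j^2=|Y|^2$. Then $\dv Y=\sum(X_jy_j+y_j\dv X_j)$, and
\eqref{Fisher} yields
\[
\int(\dv Y-|Y|^2)\,d\mu\leq C\|Y\|_{L^2(\mu)}-\|Y\|^2_{L^2(\mu)}\leq C^2/4 ,
\]
with $C$ independent of $Y$. So (d) implies (a).
\end{proof}

\begin{lemma}\label{LemP}
A compact set $E\subset b\D$ has property $(\Pt_{n-1})$ if and only if it carries
no Levi flat measure.
\end{lemma}

\begin{proof}
Let $\nu=\nabla\rho$, let $J$ be the complex structure, and let $D$ denote
Euclidean differentiation. The function $\mathcal L(p)=\Delta_{H_p}\rho(p)$ is a
positive multiple of the trace of the Levi form. It is nonnegative and vanishes
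exactly on $W$. Differentiating $\langle X_j,\nu\rangle=\langle X_j,J\nu\rangle=0$
along $X_j$, we find
\[
\sum_j\langle D_{X_j}X_j,\nu\rangle=-\mathcal L,\qquad
\sum_j\langle D_{X_j}X_j,J\nu\rangle=\sum_jD^2\rho(X_j,JX_j)=0 .
\]
The last sum vanishes because it is the trace on $H$ of a product of a symmetric
and a skew-symmetric map. Since
$\Delta_H\lambda=\sum_j(X_j^2-D_{X_j}X_j)\lambda$, there is a fixed horizontal
field $Y_0$ such that
\begin{equation}\label{ambient}
\Delta_H\lambda=\Delta_b\lambda+Y_0\lambda+\mathcal L\,\partial_\nu\lambda
\quad\text{on }b\D
\end{equation}
for every smooth ambient function $\lambda$. Put $c_0=\frac14\max|Y_0|^2$.

If $\lambda$ satisfies \eqref{Ptilde} on $E$, then by \eqref{ambient} the function
$f=\lambda/2$, cut off away from $E$, satisfies
$\Delta_bf-|\nabla_bf|^2\geq A/2-c_0$ on $E\cap W$. By Lemma \ref{LemKey},
property $(\Pt_{n-1})$ thus excludes Levi flat measures on $E$.

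Conversely, suppose that there is no such measure. Take $f$ as in Lemma
\ref{LemKey}(c) for the set $E\cap W$, and extend it to be constant along normals.
Put
\[
\lambda=\tfrac12f+C_1\rho+C_2\rho^2,\qquad A'=A/2-c_0-1 .
\]
By \eqref{ambient}, $\Delta_H\lambda-|\nabla_H\lambda|^2>A'$ on $E\cap W$. The left
side does not depend on $C_2$, and $C_1$ contributes $C_1\mathcal L$ to it. For
large $C_1$ the inequality therefore holds on all of $E$. At boundary points, the
term $C_2\rho^2$ contributes $2C_2|\nabla_\Pi\rho|^2$ to
$\Delta_\Pi\lambda-|\nabla_\Pi\lambda|^2$, and this is positive unless $\Pi=H_p$.
The set of pairs $(p,\Pi)$ with $p\in E$ is compact. So for large $C_2$,
\eqref{Ptilde} holds with $A'$ in place of $A$.
\end{proof}

\begin{lemma}\label{LemNull}
If $\mu$ is a Levi flat measure and $\sigma(\supp\mu)=0$, then $\supp\mu\subset Z$.
If $\sigma(W_\infty)=0$, then $Z$ is the closure of the union of the supports of
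all Levi flat measures.
\end{lemma}

\begin{proof}
Let $B$ be a small closed ball centered at $p\in\supp\mu$, and let $\zeta$ be a
cutoff function supported in $B$ with $\zeta(p)\neq0$. Applying \eqref{Fisher} to
$\zeta^2g$ shows that $\zeta^2\mu$, normalized, has finite information. So Lemma
\ref{LemKey}(b) fails for $E=B\cap\supp\mu$, and there are $v_k$ as in
\eqref{concentrate}. They tend to zero in $L^2$ outside each neighborhood of $E$.
Because $\sigma(E)=0$, they tend to zero weakly. Multiplying by a cutoff function
equal to $1$ near $B$ and normalizing, we get a Weyl sequence supported near $B$.
Hence $p\in Z$.

Next, $\sigma(W\setminus W_\infty)=0$. Indeed, a smooth function vanishes to
infinite order at almost every point of its zero set, so the Levi form vanishes to
infinite order at almost every $p\in W$. For such $p$, every iterated bracket of
horizontal fields is horizontal modulo a field that vanishes to infinite order at
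$p$. Thus $p\in W_\infty$. If $\sigma(W_\infty)=0$, the first assertion therefore
applies to every Levi flat measure. The reverse inclusion is \eqref{Zmeasure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $N_{n-1}$ be compact, so that $Z=\emptyset$ by \eqref{NZ}. By Lemma
\ref{LemNull}, a compact null set carries no Levi flat measure. By Lemma
\ref{LemP}, it has property $(\Pt_{n-1})$. If $\sigma(W_\infty)=0$, Lemma
\ref{LemNull} also gives (v).

The remaining implications do not use $\sigma(W_\infty)=0$. Lemma \ref{LemP} shows
that (v) is equivalent to (ii), and (ii) clearly implies (iii). By Lemmas
\ref{LemKey} and \ref{LemP}, each of (iii) and (iv) says that $W_\infty$ carries no
Levi flat measure. In that case $Z=\emptyset$, by \eqref{Zmeasure} and
$Z\subset W_\infty$. Now (i) follows from \eqref{NZ}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The first assertion of Theorem \ref{ThmMain}, applied to $\D$, shows that
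$W_\infty(\D')$ has property $(\Pt_{n-1})$. This is condition (iii) for $\D'$.
\end{proof}

\section{Proof of Theorem \ref{ThmHankel}}

In this section norms and inner products are taken on $\D$. The $(0,n-1)$-form
\begin{equation}\label{Upsilon}
\Upsilon=\sum_{j=1}^n(-1)^{j-1}\frac{\partial\rho}{\partial z_j}\,
d\zb_1\wedge\dots\wedge\widehat{d\zb_j}\wedge\dots\wedge d\zb_n
\end{equation}
spans the tangential forms near $b\D$. To test a Hankel operator we need
holomorphic functions, and the following lemma provides them.

\begin{lemma}\label{LemGauss}
Let $u_k\in C^\infty(\Dc)$, with $\|u_k\|+\|\dbar u_k\|$ bounded. If
$\|P_0(gu_k)\|\to0$ for every $g\in C^\infty(\Dc)$, then $\|u_k\|\to0$.
\end{lemma}

\begin{proof}
Passing to subsequences, we may assume that $|u_k|^2dV$ and $|\dbar u_k|^2dV$
converge weak$^*$ to measures $\mu_0$ and $\mu_1$ on $\Dc$. Fix $t>0$ and
$a\in\C^n$, and put $g=e^{-t|z-a|^2}$. Let $h_k$ be the orthogonal projection of
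$u_k$ onto the holomorphic functions in $L^2(\D,g\,dV)$. H\"ormander's estimate
\cite{Hormander65} gives
\[
\int_\D|u_k-h_k|^2g\,dV\leq\frac1t\int_\D|\dbar u_k|^2g\,dV .
\]
The $h_k$ are bounded in $L^2(\D)$, so
$\int|h_k|^2g\,dV=\langle P_0(gu_k),h_k\rangle\to0$. Hence
$\int g\,d\mu_0\leq t^{-1}\int g\,d\mu_1$. Integrating over $a\in\C^n$, we obtain
$\mu_0(\Dc)\leq t^{-1}\mu_1(\Dc)$. Now let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHankel}]
By Lemma \ref{LemNull}, (iii) says that $\dbar_b\phi=0$ on $Z$. Assume this, and
let $f_k\to0$ weakly in $K^2_{(0,n-2)}(\D)$. The forms
$\alpha_k=N_{n-1}(\dbar\phi\wedge f_k)$ tend to zero weakly in
$\dom(\dbar)\cap\dom(\dbar^*)$ with the graph norm. By Kohn's formula,
$H^{n-2}_\phi f_k=\dbar^*\alpha_k$, so that
\[
\|H_\phi^{n-2}f_k\|^2=\langle\alpha_k,\dbar\phi\wedge f_k\rangle .
\]
As in \cite{CSS20}, section 3, we split $\alpha_k$ into an interior, a normal, and
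a tangential part. The first two tend to zero in norm, by Lemma
\ref{LemTransfer}(a) and \eqref{maximal}. The tangential part is pointwise
orthogonal to $\dbar\rho\wedge f_k$. Its contribution is therefore
$O(\|g\alpha_k\|\,\|f_k\|)$, where $g\in C(\Dc)$ equals $|\dbar_b\phi|$ on $b\D$.
This also tends to zero, by Lemma \ref{LemTransfer}(a). So (iii) implies (i).
Trivially (i) implies (ii).

Assume (ii), and suppose that $\dbar_b\phi(p)\neq0$ at some $p\in Z$. Choose a
$(0,n-2)$-form $\beta$ with constant coefficients so that the pointwise inner
product $\psi$ of $\dbar\phi\wedge\beta$ with $\Upsilon$ has no zero in a closed
neighborhood $U$ of $p$ in $\Dc$. Let $u_k$ be as in Lemma \ref{LemTransfer}(b),
supported in $U$. By Lemma \ref{LemGauss}, there is $g\in C^\infty(\Dc)$ such that
$h_k=P_0(gu_k)$ does not tend to zero in norm. It does tend to zero weakly, so
$\|H^{n-2}_\phi(h_k\beta)\|\to0$. For $\gamma\in C^\infty(\Dc)$, the forms
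$\dbar^*(\gamma u_k\Upsilon)$ are bounded in $L^2$. Since
$\dbar H^{n-2}_\phi(h_k\beta)=\dbar\phi\wedge h_k\beta$, we get
\[
\int_\D\psi\overline{\gamma}\,h_k\overline{u_k}\,dV
=\langle\dbar\phi\wedge h_k\beta,\gamma u_k\Upsilon\rangle
=\langle H^{n-2}_\phi(h_k\beta),\dbar^*(\gamma u_k\Upsilon)\rangle\to0 .
\]
By uniform approximation, the integral on the left tends to zero for every
$\gamma\in C(\Dc)$. Choose $\gamma$ with $\overline\psi\gamma=g$ on $U$. The
integral then equals $\langle h_k,gu_k\rangle=\|h_k\|^2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{ThmExample}}

We construct a hypersurface that is Levi flat except over a family of small discs
in the plane, called holes. The holes have small total capacity, and this produces
a Levi flat measure. As in \cite{ChristFu05} and \cite{Yuan26}, holonomy around
holes costs energy. In those papers the holonomy is commutative. Here it consists
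of affine maps of a line. The commutator of a dilation of size $2^{-e}$ and a
translation of size $2^{-e'}$ is a translation of size $2^{-e-e'}$. So about
$\sqrt L$ holes suffice to act on $L$ dyadic ranges of frequencies, and this saving
reconciles compactness with small capacity.

\begin{proof}[Proof of Theorem \ref{ThmExample}]
We index the entries of $\omega$ by $m\geq m_0$, where $m_0$ is a large integer.

\smallskip
\emph{Step 1: the holes.} Put $L_m=64^m$ and $r_m=2^{-48^m}$. Consider the two
lists of exponents
\[
e=L_m+j\quad(0\leq j<8^m),\qquad e'=L_m+8^mj\quad(0\leq j<126\cdot8^m).
\]
Every integer in $[2L_m,2L_{m+1})$ is of the form $e+e'$. To each dyadic square
$Q\subset[-1,1]^2\subset\C$ of side $2^{-m}$ we attach $127\cdot8^m$ distinct
points $c$ of the translate $Q+2^{1-m}$, one for each entry of the two lists. We
call $c$ of the first or second kind accordingly, and write $e(c)$ for its
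exponent. We take $\im c$ equal to the height of the center of $Q$, and the real
part of $c$ equal to an odd multiple of $2^{-5m}$. There is room for this when
$m\geq8$. For $z\in Q$ we have
\begin{equation}\label{distance}
2^{-m}\leq|z-c|\leq4\cdot2^{-m}.
\end{equation}
The open discs $D(c,r_m)$ are the \emph{holes of generation $m$}. There are
$O(32^m)$ of them, and they are \emph{active} if $\omega_m=1$. Holes of different
generations may overlap. However, a center of generation $m$ has distance at least
$2^{-5m-5}$ from every other center of generation at most $m+1$. Let $\mathcal O$
be the union of the active holes.

Fix a smooth function $\kappa\geq0$ on $\C$ with integral $1$ that is positive
exactly on the open unit disc. Put $\kappa_c(z)=r_m^{-2}\kappa((z-c)/r_m)$ and
\[
a=\sum_{c\text{ active, first kind}}2^{-e(c)}\kappa_c,\qquad
b=5\sum_{c\text{ active}}2^{-e(c)}\kappa_c .
\]
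For every $k$, the series $\sum_m32^m2^{-L_m}r_m^{-k}$ converges. So $a$ and $b$
are smooth, depend continuously on $\omega$ in $C^\infty$, and tend to $0$ in
$C^\infty$ as $m_0\to\infty$, uniformly in $\omega$. For $|t|\leq4$, the function
$ta+b$ is positive on $\mathcal O$ and zero elsewhere.

\smallskip
\emph{Step 2: the domains.} Write $z=x+iy$. On $\{|z|<4\}$, solve
\[
\Delta\theta=a,\qquad
\Delta\psi+2(\theta_x\psi_y-\theta_y\psi_x)+|\nabla\theta|^2\psi=b ,
\]
with zero boundary values. The second operator is a small perturbation of
$\Delta$. Thus $\theta$ and $\psi$ exist and are smooth. Like $a$ and $b$, they
are continuous in $\omega$ and small for large $m_0$. Put
\[
\varrho(z,w)=\psi(z)-\im\big(we^{-i\theta(z)}\big).
\]
The hypersurface $M=\{\varrho=0\}$ has coordinates $(z,t)$ given by
$w=e^{i\theta}(t+i\psi)$. With $d^c=i(\dbar-\partial)$, the restriction of
$d^c\varrho$ to $M$ is
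\[
\Theta=dt+t\alpha+\beta,\qquad\text{where }\ \alpha=d^c\theta,\quad
\beta=d^c\psi-\psi\,d\theta .
\]
The two equations above say that
\begin{equation}\label{curvature}
d\alpha=a\,dx\wedge dy,\qquad d\beta+\alpha\wedge\beta=b\,dx\wedge dy .
\end{equation}
Hence $d\Theta=(ta+b)\,dx\wedge dy$ on $\ker\Theta$. So the part of $M$ with
$|t|\leq4$ is pseudoconvex, and it is strictly pseudoconvex exactly over
$\mathcal O$.

We close up $M$ by a familiar device (compare \cite{Bell86}). Write $p=(z,w)$, and
let $\mathcal H_\varrho$ denote the complex Hessian. A point $p$ with $|p|\leq2$
lies within $O(|\varrho(p)|)$ of the pseudoconvex part of $M$. Therefore
\[
\mathcal H_\varrho(\xi)\geq
-C\big(|\varrho|\,|\xi|^2+|\xi|\,|\partial\varrho(\xi)|\big)
\quad\text{for }|p|\leq2,
\]
uniformly in $\omega$. Let $s=|p|^2-1$. Put $\chi(s)=C_1e^{-1/s}$ for $s>0$ and
$\chi(s)=0$ for $s\leq0$, and define
\[
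\D_\omega=\{|p|<2:\ \varrho+\chi(s)<0\}.
\]
For large $C_1$, the function $\varrho+\chi$ is positive on $\{|p|=2\}$. At its
zeros, $\chi\leq3$, so that $s\leq1/\log(C_1/3)$ is as small as we wish. At a zero
with $s>0$, a complex tangent vector $\xi\neq0$ satisfies
$\partial\varrho(\xi)=-\chi s^{-2}\partial s(\xi)$. Consequently
\begin{align*}
\mathcal H_{\varrho+\chi}(\xi)
&\geq\chi\Big((s^{-2}-C)|\xi|^2-Cs^{-2}|\xi|\,|\partial s(\xi)|
+\tfrac12s^{-4}|\partial s(\xi)|^2\Big)\\
&\geq\chi\,\big(s^{-2}-C-\tfrac12C^2\big)|\xi|^2>0 .
\end{align*}
Let $R=(p-p_0)\cdot\nabla$ with $p_0=(0,i/2)\in\D_\omega$. Since $\varrho$ is
$C^1$-close to $-\im w$, we have $R\varrho\geq\varrho+\frac14$. Also $Rs\geq1$
where $s\geq0$, and $\chi'\geq\chi$ where $s\leq1$. Thus
$R(\varrho+\chi)\geq\frac14$ at every zero of $\varrho+\chi$. It follows that
$\D_\omega$ is a smooth, star-shaped, pseudoconvex domain, and that its boundary,
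as a radial graph, depends continuously on $\omega$ in $C^\infty$. The boundary
agrees with $M$ in $\{|p|\leq1\}$, and
\[
W=\{p\in M:\ |p|\leq1,\ z\notin\mathcal O\}.
\]

Write $\alpha=\alpha_1dx+\alpha_2dy$, and likewise for $\beta$. The horizontal
fields of $M$ are spanned by the two components of
\[
\nabla_0=\big(\partial_x-(t\alpha_1+\beta_1)\partial_t,\
\partial_y-(t\alpha_2+\beta_2)\partial_t\big).
\]
Put $\E_0(v)=\int(|\nabla_0v|^2+|v|^2)\,dx\,dy\,dt$, the integral being over
$\{|z|<2\}\times\R$. On $b\D_\omega\cap\{|p|<1\}$, the quantities $dx\,dy\,dt$ and
$|\nabla_0v|$ are comparable to $d\sigma$ and $|\nabla_bv|$, uniformly in $\omega$.
Norms of functions of $(z,t)$ will refer to $dx\,dy\,dt$.

\smallskip
\emph{Step 3: proof of (i).} For each hole, active or not, let $f_c$ equal $1$ on
$D(c,2r_m)$, vanish outside $D(c,\sqrt{r_m})$, and interpolate linearly in
$\log|z-c|$ in between. Then $\|f_c\|^2_{W^1(\C)}\lesssim48^{-m}$. So $f=\sup_cf_c$
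satisfies $\|f\|^2_{W^1(\C)}\lesssim\sum_{m\geq m_0}(32/48)^m$. Fix nonzero real
functions $\eta_0\in C_0^\infty(\{|z|<\frac12\})$ and
$\eta_1\in C_0^\infty((-\frac12,\frac12))$. For large $m_0$, the function
\[
v_0(z,t)=\eta_0(z)(1-f(z))\,\eta_1(t)
\]
is a nonzero element of $W^1(b\D_\omega)$ that vanishes outside $W$. By
\eqref{parts}, a multiple of $v_0^2\sigma$ is a Levi flat measure. Lemma
\ref{LemP} gives (i).

\smallskip
\emph{Step 4: proof of (ii).} Suppose first that only finitely many holes are
active. We claim that there is a Weyl sequence with $\E\leq C_2$, where $C_2$ does
not depend on $\omega$. Mollify $v_0$ in $z$ to get a smooth $v_*$ with
$\|v_*\|\geq\frac12\|v_0\|$ and $\E_0(v_*)\leq2\E_0(v_0)$. We can do this so that
the projection $G$ of $\supp v_*$ to the $z$-plane misses $\overline{\mathcal O}$.
Cover $G$ by finitely many small discs $V_j$ whose closures miss
$\overline{\mathcal O}$, and choose $\zeta_j\in C_0^\infty(V_j)$ with
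$\sum\zeta_j=1$ near $G$. By \eqref{curvature}, over $V_j$ we can write
$\alpha=dA_j$ and $e^{A_j}\Theta=dF_j$, where $F_j=e^{A_j(z)}t+B_j(z)$. In
particular $\nabla_0F_j=0$. Over a nonempty intersection $V_j\cap V_k$,
\[
F_j=\lambda_{jk}F_k+b_{jk}
\]
with constants $\lambda_{jk}>0$ and $b_{jk}\in\R$.

The $\lambda_{jk}$ generate a finitely generated abelian group. So for every
$\ep>0$ there is a finite nonempty set $S\subset(0,\infty)$ such that each
symmetric difference of $S$ and $\lambda_{jk}S$ has at most $\ep^2|S|$ elements.
By Dirichlet's simultaneous approximation theorem, there is a sequence
$\tau\to\infty$ along which $e^{i\tau\lambda b_{jk}}\to1$ for all $\lambda\in S$
and all $j,k$. Put
\[
\Phi_{j,\tau}=|S|^{-1/2}\sum_{\lambda\in S}e^{i\tau\lambda F_j},\qquad
u_\tau=v_*\sum_j\zeta_j\Phi_{j,\tau}.
\]
By the Riemann--Lebesgue lemma in $t$, we have $u_\tau\to0$ and
$|\Phi_{j,\tau}|^2\to1$ weakly, and
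\[
\limsup_\tau\|\Phi_{j,\tau}-\Phi_{k,\tau}\|_{L^2((V_j\cap V_k)\times[-1,1])}
\lesssim\ep .
\]
Over $V_k\cap G$ we have
\[
\sum_j\zeta_j\Phi_{j,\tau}=\Phi_{k,\tau}+\sum_j\zeta_j(\Phi_{j,\tau}-\Phi_{k,\tau}),
\qquad
\nabla_0\sum_j\zeta_j\Phi_{j,\tau}=\sum_j(\Phi_{j,\tau}-\Phi_{k,\tau})\nabla\zeta_j .
\]
Hence $\liminf\|u_\tau\|\geq\|v_*\|-O(\ep)$ and
$\limsup\E_0(u_\tau)\leq\E_0(v_*)+O(\ep)$. The constants in $O(\ep)$ depend on
$\omega$, but $\ep$ is at our disposal. Taking real or imaginary parts and
normalizing proves the claim.

For arbitrary $\omega$, let $\lambda_k(\omega)$ be the infimum, over all
$k$-dimensional subspaces of $C^\infty(b\D_\omega,\R)$, of the maximum of
$\E(v)/\|v\|^2$ on the subspace. Identifying the boundaries by radial projection,
we see that $\lambda_k$ is upper semicontinuous. So
\[
\mathcal G=\{\omega:\ \lambda_k(\omega)<C_2+1\text{ for all }k\}
\]
is a $G_\delta$ set. For a Weyl sequence, $\langle v_j,v_k\rangle$ and
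$\langle\Delta_bv_j,v_k\rangle$ tend to $0$ as $k\to\infty$ with $j$ fixed. The
claim therefore gives $\lambda_k(\omega)\leq C_2$ for all $k$ whenever $\omega$ has
finitely many nonzero entries. Thus $\mathcal G$ is dense. For
$\omega\in\mathcal G$ we can choose inductively an orthonormal sequence with
$\E\leq C_2+1$. Then $Z\neq\emptyset$ by \eqref{offZ}, and (ii) follows from
\eqref{NZ}.

\smallskip
\emph{Step 5: holonomy.} From now on, $\omega_m=1$ for all large $m$, and only such
$m$ are considered. Let $Q$ be a square of generation $m$, let $z\in Q$, and let
$c$ be attached to $Q$. Put $D_{z,c}=D(c,2^{-6m}|z-c|)$. By \eqref{distance}, this
disc contains the hole at $c$ and has radius at most $4\cdot2^{-7m}$. We call $z$
\emph{$m$-good} if none of the discs $D_{z,c}$ meets an active hole of generation
at most $m+1$, other than the one at its center. Let $G_m$ be the set of $m$-good
points; the edges of the dyadic squares form a null set and will be ignored.

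Suppose that $z\notin\mathcal O$ is not $m$-good, and let $m'$ be the generation of
the offending hole. The separation of the centers forces $r_{m'}\geq2^{-6m}$, that
is, $48^{m'}\leq6m$. There are $O(m)$ holes of such generations, and $z$ lies in an
annulus of width $5\cdot2^{-m}$ around one of them. These points $z$ have total
area $O(m2^{-m})$. By the Borel--Cantelli lemma,
\begin{equation}\label{BC}
\text{almost every $z\in[-1,1]^2\setminus\mathcal O$ lies in }\
G^{(j)}=\bigcap_{m\geq j}G_m\ \text{ for some $j$.}
\end{equation}

Let $\gamma_{z,c}$ be the loop that runs from $z$ straight toward $c$ until it
reaches $bD_{z,c}$, goes once counterclockwise around this circle, and returns
along the same segment. Its horizontal lifts solve $dt=-t\alpha-\beta$. They define
an affine map $g_{z,c}$ of the $t$-line. Given an integer
$\ell\in[2L_m,2L_{m+1})$, choose centers $c$ and $c'$ attached to $Q$, of the first
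and second kind, with $e(c)+e(c')=\ell$. The commutator
$g_{z,c}\,g_{z,c'}\,g_{z,c}^{-1}\,g_{z,c'}^{-1}$ is a translation
$t\mapsto t+h_\ell(z)$. We claim that
\begin{equation}\label{translation}
2^{-\ell}\leq h_\ell(z)\leq8\cdot2^{-\ell},\qquad z\in G_m .
\end{equation}

Put $\delta=2^{-1000L_m}$, and note that $\ell<128L_m$. The generations beyond
$m+1$ contribute at most $\delta$ to $a$ and to $b$. By Stokes' theorem and
\eqref{curvature},
\[
g_{z,c}(t)=\lambda t+O(1),\qquad\lambda=\exp\big(-2^{-e(c)}+O(\delta)\big).
\]
On $D_{z,c'}$ we have $a=O(\delta)$. By the Poincar\'e lemma, $\alpha=dA+\alpha'$
there, with $\alpha'=O(\delta)$ and $A(c')=0$. Along horizontal curves,
$d(e^At)=-e^A\beta-e^At\,\alpha'$. Moreover, by \eqref{curvature},
\[
\int_{bD_{z,c'}}e^A\beta=\int_{D_{z,c'}}e^Ab\,dx\,dy+O(\delta)
=(5+o(1))\,2^{-e(c')}\qquad(m\to\infty).
\]
Transport along the segment is an affine map close to the identity. After
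conjugating by it, we obtain
\[
g_{z,c'}(t)=(1+O(\delta))\,t-B,\qquad B=(5+o(1))\,2^{-e(c')} .
\]
The commutator of $\lambda t+k$ and $\lambda't+k'$ is translation by
$(\lambda-1)k'-(\lambda'-1)k$. So
$h_\ell(z)=(1-\lambda)B+O(\delta)=(5+o(1))2^{-\ell}$, which proves
\eqref{translation}.

We next estimate the cost of this translation. Let $Q^*$ be the square concentric
with $Q$ and ten times as wide. We claim that for smooth $v$ decaying rapidly
in $t$,
\begin{equation}\label{loop}
\|v(z,t+h_\ell(z))-v(z,t)\|_{L^2(Q\times\R)}
\lesssim m2^{-m}\|\nabla_0v\|_{L^2(Q^*\times\R)} .
\end{equation}
Each of the four loops in the commutator has the form $r\mapsto c+k(r)(z-c)$, or
the same with $c'$. Here the complex function $k$ is independent of $z$, and
$\int|k'/k|\,dr=12m\log2+2\pi$. For fixed $r$, consider the map that sends
$(z,t)\in Q\times\R$ to the current point of the lifted path. It is injective into
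$Q^*\times\R$. Its Jacobian is at least $|k(r)|^2/2$, because $\alpha$ is small and
the path is short. The speed of the projected path is at most $4\cdot2^{-m}|k'(r)|$.
Integrating the derivative of $v$ along the lifted path and applying Minkowski's
inequality gives \eqref{loop}.

\smallskip
\emph{Step 6: proof of (iii).} Choose a smooth even function $\varphi$, supported
in $\{\frac1{32}\leq|\tau|\leq\frac18\}$, with
$\sum_{\ell\in\mathbb Z}\varphi(2^{-\ell}\tau)^2=1$ for $\tau\neq0$. Let $S_\ell$
be the Fourier multiplier $\varphi(2^{-\ell}\tau)$ in the variable $t$. Its
commutator with $\nabla_0$ is, up to sign, $(\alpha_1,\alpha_2)$ times the
multiplier $2^{-\ell}\tau\varphi'(2^{-\ell}\tau)$. Hence
\[
\sum_\ell\E_0(S_\ell v)\lesssim\E_0(v),\qquad
v\in C_0^\infty(\{|z|<1\}\times\R).
\]
Let $2L_m\leq\ell<2L_{m+1}$ and $z\in G_m$. By \eqref{translation},
$|e^{i\tau h_\ell(z)}-1|\gtrsim1$ for all frequencies $\tau$ of
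$S_\ell v(z,\cdot)$. We apply Plancherel's theorem in $t$, then \eqref{loop}, and
sum over $Q$. The squares $Q^*$ have bounded overlap, so
$\|S_\ell v\|^2_{L^2(G_m\times\R)}\lesssim m^24^{-m}\E_0(S_\ell v)$. Thus, for
large $m\geq j$,
\begin{equation}\label{high}
\sum_{\ell\geq2L_m}\|S_\ell v\|^2_{L^2(G^{(j)}\times\R)}
\lesssim m^24^{-m}\E_0(v).
\end{equation}

Suppose that $v_k$ is a Weyl sequence supported in a compact subset of
$b\D_\omega\cap\{|p|<1\}$, and put $U_k(z)=\|v_k(z,\cdot)\|_{L^2(\R)}$. The Fourier
transforms $\widehat{v_k}(\xi,\tau)$ in all three variables tend to zero pointwise
and boundedly. The form of $\nabla_0$ shows that
$\int|\xi|^2(1+\tau^2)^{-1}|\widehat{v_k}|^2$ is bounded. Therefore
$\int_{|\tau|\leq\tau_0}|\widehat{v_k}|^2\to0$ for every $\tau_0$. Together with
\eqref{high}, this gives $U_k\to0$ in $L^2(G^{(j)})$ for each $j$. By \eqref{offZ},
$U_k\to0$ in $L^2$ on compact subsets of $\mathcal O$ as well. In view of
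\eqref{BC}, $U_k\to0$ in measure.

On the other hand, integration by parts in $t$ gives
\[
\nabla(U_k^2)=2\int v_k\nabla_0v_k\,dt-(\alpha_1,\alpha_2)\,U_k^2 .
\]
So $|\nabla U_k|\lesssim\|\nabla_0v_k(z,\cdot)\|_{L^2(\R)}+U_k$. The $U_k$ are thus
bounded in $W^1(\C)$, and hence in $L^4(\C)$. As they are supported in the unit
disc, it follows that $U_k\to0$ in $L^2$. This contradicts the normalization of
$v_k$.

We have shown that $Z$, which is a subset of $W$, lies in the unit sphere
$\{s=0\}$. The sphere has property $(\Pt_1)$, as the functions
$\lambda=As+A^2s^2/2$ show. By Lemma \ref{LemP} and \eqref{Zmeasure},
$Z=\emptyset$. Now (iii) follows from \eqref{NZ}.
\end{proof}

\section{Appendix}

It remains to relate the set $Z$ to forms on $\D$. The transfer of estimates
between a domain and its boundary by microlocalization is well established; see
\cite{Kohn02,Khanh17}. The use of maximal estimates on parallel hypersurfaces
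follows \cite{FuStraube02}, section 4. We prove the local version that we need.
In the terminology of \cite{CelikStraube09}, it says that $Z$ is the common zero
set of the compactness multipliers for $(0,n-1)$-forms.

Let $\mathcal D=\dom(\dbar)\cap\dom(\dbar^*)\subset L^2_{(0,n-1)}(\D)$, with the
graph norm. Recall that $N_{n-1}$ is compact exactly when $\mathcal D$ embeds
compactly in $L^2_{(0,n-1)}(\D)$ (\cite{StraubeBook}, chapter 4). So the following
lemma contains \eqref{NZ}. The form $\Upsilon$ was defined in \eqref{Upsilon}.

\begin{lemma}\label{LemTransfer}
(a) If $g\in C(\Dc)$ vanishes on $Z$, then multiplication by $g$ is compact from
$\mathcal D$ to $L^2_{(0,n-1)}(\D)$.

(b) Let $p\in Z$. There are functions $u_k\in C^\infty(\Dc)$, supported in any
prescribed neighborhood of $p$, such that $\|u_k\|=1$, $u_k\to0$ weakly,
$\|\dbar u_k\|$ is bounded, and $\gamma u_k\Upsilon$ is bounded in $\mathcal D$ for
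every $\gamma\in C^\infty(\Dc)$.
\end{lemma}

\begin{proof}
Identify a collar of the boundary with $b\D\times[0,r_0)$, where $r=-\rho$. Extend
the fields $X_j$ and $T=-J\partial_r|_{r=0}$ so that they are independent of $r$.
For $u\in C^\infty(\Dc)$ supported in the collar, put
\[
\tn u=\|u\|+\|\dbar u\|+\sum_j\|X_ju\|+\|r\nabla u\| .
\]
A function vanishing on $b\D$ has its full gradient controlled in $L^2$ by its
$\dbar$. Applied to $ru$, this gives $\|r\nabla u\|\lesssim\|u\|+\|\dbar u\|$. The
form $u\Upsilon$ belongs to $\dom(\dbar^*)$. Up to sign and to terms of order zero,
the coefficients of $\dbar^*(u\Upsilon)$ are
$\rho_{z_j}u_{z_k}-\rho_{z_k}u_{z_j}$. The fields occurring here span
$T^{1,0}(b\D)$ at the boundary. Therefore
\begin{equation}\label{equivalent}
\tn u\approx\|u\|+\|\dbar u\|+\|\dbar^*(u\Upsilon)\|,\qquad
\|u\Upsilon\|_{\mathcal D}\lesssim\tn u .
\end{equation}

Let $f\in\mathcal D$ be smooth on $\Dc$ and supported in the collar. Write
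$f=u\Upsilon+f'$ with $f'$ pointwise orthogonal to $\Upsilon$. The normal part $f'$
vanishes on $b\D$. By the Morrey--Kohn--H\"ormander inequality,
$\|f\|_{\mathcal D}$ controls all $\zb$-derivatives of the coefficients of $f$. It
therefore controls $\|f'\|_1$, and then $\|\dbar^*(u\Upsilon)\|$. So we have the
maximal estimate
\begin{equation}\label{maximal}
\tn u+\|f'\|_1\lesssim\|f\|_{\mathcal D}.
\end{equation}
Forms smooth on $\Dc$ are dense in $\mathcal D$ (\cite{StraubeBook}, Proposition
2.3), so it suffices to consider these.

To prove (a), we may assume, by uniform approximation, that $g$ is smooth and
vanishes near $Z$. By interior ellipticity, \eqref{maximal}, and Rellich's lemma,
it suffices to show that $\{gu:\tn u\leq1\}$ is precompact in $L^2$. Choose
$\zeta\in C^\infty(b\D)$ supported outside $Z$ and equal to $1$ on
$b\D\cap\supp g$. The functions $g(1-\zeta)u$ vanish on $b\D$, so they are bounded
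in $W^1(\D)$. As for $\zeta u$, \eqref{offZ} implies that for each $\ep>0$,
\[
\|\zeta v\|^2\leq\ep\big(\E(v)+\|v\|^2\big)+C_\ep\|v\|^2_{-1},\qquad
v\in C^\infty(b\D).
\]
Applying this to $u(\cdot,r)$ and integrating in $r$ gives
\[
\|\zeta u\|^2\lesssim\ep\,\tn u^2+C_\ep\int_0^{r_0}\|u(\cdot,r)\|_{-1}^2\,dr .
\]
The field $\partial_r+iJ\partial_r$ is of type $(0,1)$, and $J\partial_r$ is tangent
to the level sets of $r$. So $\partial_ru$ is bounded in $L^2(dr;W^{-1}(b\D))$. By
the Aubin--Lions lemma, the functions $u$ form a precompact set in that space. The
last inequality now shows that the functions $\zeta u$ form a precompact set in
$L^2$. This proves (a).

For (b), use coordinates $x$ on $b\D$ near $p$, and let $\tau(x,\xi)$ be the symbol
of $-iT$. At $p$, the common zeros of the symbols of the $X_j$ form a line on which
$\tau$ does not vanish identically. Let $\chi(\xi)$ be a real symbol of order zero
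that vanishes for $|\xi|\leq1$ and equals $1$, for $|\xi|\geq2$, in a conic
neighborhood of the half-line where $\tau>0$. Let $\zeta(x)$ and $\zeta_1(r)$ be
cutoff functions equal to $1$ near $p$ and near $0$. With small enough supports,
$\tau\geq c|\xi|$ on $\supp\zeta\times\supp\chi$. Then
\[
k(x,\xi;r)=\zeta_1(r)\,\zeta(x)\,\chi(\xi)\,(2\tau)^{1/2}e^{-r\tau}
\]
is a symbol of class $S^0_{1,0}$ with values in the Hilbert space
$L^2((0,\infty),dr)$. Let $\mathcal P$ be the corresponding pseudodifferential
operator. It maps smooth functions on $b\D$ to smooth functions on $\Dc$ supported
near $p$.

The symbols $rk$ and $r\partial_rk$ have orders $-1$ and $0$. The symbols
$\partial_rk+\tau k$ and $\int|k|^2dr-\zeta^2\chi^2$ have order $-\infty$. By the
symbol calculus, the operators $\mathcal P$, $r\nabla\mathcal P$,
$(\partial_r-iT)\mathcal P$, and $[X_j,\mathcal P]$ are bounded in $L^2$. Moreover,
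with respect to the coordinate measures, $\mathcal P^*\mathcal P-\zeta^2\chi(D)^2$
has order $-1$. Every field of type $(0,1)$ is a combination of $\partial_r-iT$,
the $X_j$, and a field divisible by $r$. So for $v$ supported near $p$,
\begin{equation}\label{extension}
\tn{\mathcal Pv}^2\lesssim\E(v)+\|v\|^2 .
\end{equation}

Now let $v_k$ be a Weyl sequence supported sufficiently close to $p$. Near $p$, the
system $(X_j)$ is elliptic for large $\xi$ in the support of
$1-\chi(\xi)-\chi(-\xi)$. So $(1-\chi(D)-\chi(-D))v_k$ is bounded in $W^1$. Since
$\widehat{v_k}\to0$ pointwise and boundedly, this sequence tends to zero in $L^2$.
Because $v_k$ is real, $\|\chi(D)v_k\|=\|\chi(-D)v_k\|$. Hence
$\liminf\|\chi(D)v_k\|>0$, and therefore $\liminf\|\mathcal Pv_k\|>0$. Also
$\mathcal Pv_k\to0$ weakly. By \eqref{extension} and \eqref{equivalent}, the
functions $u_k=\mathcal Pv_k/\|\mathcal Pv_k\|$, for large $k$, have the required
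properties.
\end{proof}

\end{document}
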